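\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathfrak m}
\newcommand{\ex}{\mathbf e}
\newcommand{\Hn}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[Free boundary tangent flows beyond half-cylinders]{Uniqueness of free boundary tangent flows beyond half-cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that all tangent flows at the first singular time of an embedded free boundary mean curvature flow of compact surfaces in a Riemannian three-manifold are unique. Nothing is assumed about their shape or multiplicity, or about the curvature of the barrier. In every dimension, and for arbitrary integral free boundary Brakke flows, we prove uniqueness with a rate for multiplicity one halves of compact, asymptotically conical and cylindrical shrinkers. The main tool is a \L ojasiewicz inequality for single time slices, regarded as varifolds. For surfaces with cylindrical ends, other than the cylinder, we also use a recent theorem of OpenAI on formal deformations of shrinkers.
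\end{abstract}

\maketitle

\section{Introduction}

Hypersurfaces in a domain $\Omega$ move by mean curvature flow with free boundary if their velocity is the mean curvature vector and they meet $\partial\Omega$ at a right angle. The smooth theory goes back to Stahl \cite{Stahl} and Buckland \cite{Buck}. Edelen \cite{Ed} developed the corresponding Brakke flows, which have since been used to continue the evolution in the mean convex case \cite{EHIZ} and through half-cylindrical singularities \cite{Bao,BH}. By monotonicity, parabolic blow-ups at a point subconverge to self-shrinking flows, the tangent flows. We consider them for negative times, and ask whether they depend on the subsequence.

Without boundary, multiplicity one tangent flows are unique if they are compact (Schulze \cite{Sch}), cylindrical (Colding--Minicozzi \cite{CM}) or asymptotically conical (Chodosh--Schulze \cite{CS}). Hirsch--Zhu \cite{HZ} extended the first two results to forced flows and Riemannian manifolds. Building on Bamler--Kleiner \cite{BK}, a preprint of OpenAI \cite{OAI} proves uniqueness of all tangent flows of closed embedded surfaces in $\R^3$ at the first singular time.

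Less is known at a free boundary. Bao--Haslhofer \cite{BH} showed that if one tangent flow is a multiplicity one half-cylinder, then all are. Ghosh \cite{Gh} proved that the half-cylinder itself is then unique, for flows in Euclidean domains that are smooth before the singular time. Curves are treated by Bao--Sarnataro \cite{BS}.

Our first result removes every assumption on the tangent flow in the case of surfaces.

\begin{thm}\label{A}
Let $\Omega$ be a smooth Riemannian three-manifold with boundary. Let $(M_t)_{t_*\le t<t_0}$ be a smooth free boundary mean curvature flow of compact embedded surfaces, with $\partial M_t=M_t\cap\partial\Omega$. Then for every $x_0\in\Omega$ the tangent flow at $(x_0,t_0)$ is unique.
\end{thm}

To state the second result, let $\R^{n+1}_+=\{x_{n+1}\ge0\}$ and $S=\partial\R^{n+1}_+$. A \emph{model} is a connected, smooth, properly embedded shrinker $\Sigma^n\subset\R^{n+1}$, different from $S$ and invariant under reflection in $S$, of one of the following types:
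\begin{enumerate}[label=(\alph*)]
\item $\Sigma$ is compact, or smoothly asymptotic with multiplicity one to a regular cone;
\item $\Sigma$ is a rotation of $\mathbb S^{n-k}_{\sqrt{2(n-k)}}\times\R^k$, where $1\le k\le n-1$;
\item $n=2$ and $\Sigma$ has finite genus.
\end{enumerate}
Put $\Sigma_+=\Sigma\cap\R^{n+1}_+$. We write $\mu_\tau$ for the slice of the flow at time $t_0-e^{-\tau}$, dilated by $e^{\tau/2}$ in Fermi coordinates at $x_0$.

\begin{thm}\label{B}
Consider an $n$-dimensional integral free boundary Brakke flow in a smooth Riemannian manifold $\Omega^{n+1}$, and let $x_0\in\partial\Omega$. Suppose that one tangent flow at $(x_0,t_0)$ is $\sqrt{-t}\,\Sigma_+$ with multiplicity one, for a model $\Sigma$. Then it is the only tangent flow. Moreover, there is $\gamma>0$ such that
\[
\Big|\int\psi\,d\mu_\tau-\int_{\Sigma_+}\psi\,d\Hn^n\Big|=O(\tau^{-\gamma})
\]
for every compactly supported Lipschitz function $\psi$. For type {\rm(b)} one can take $\gamma=1$. The same holds at interior points, with $\Sigma$ in place of $\Sigma_+$ and no symmetry condition.
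\end{thm}

Type (b) contains the theorem of \cite{Gh}, extends it to all singular times of weak flows, and adds a rate. The flow need not be unit-regular. The exponent $\gamma=1$ cannot be improved, as one sees by cutting a nondegenerate rotationally symmetric neckpinch \cite{GS} along a hyperplane through its axis.

One input from the preprint \cite{OAI} is quoted without proof, as Theorem~\ref{arcs}. It concerns a fixed shrinker and involves no flow. We need it only for a surface that has a cylindrical end and is not a cylinder; Ilmanen has conjectured that there is none. Types (a) and (b) do not depend on it. Neither does Theorem~\ref{A} for discs, by Brendle's classification in genus zero \cite{Bre}. We do not treat general noncompact shrinkers for $n\ge3$, or higher multiplicity for weak flows.

The proofs in \cite{CM,CS,Gh,OAI} propagate a graphical description of the flow to large balls by parabolic regularity. We instead compare one time slice with a finite-dimensional family of almost stationary hypersurfaces, using the first variation formula, in the manner of Allard's blow-up argument \cite{All}. The curvature of the barrier then produces only an exponentially small additive error. Section~\ref{s2} constructs the family, and Section~\ref{s3} contains the integral estimates. Section~\ref{s4} proves the \L ojasiewicz inequality and concludes by Simon's method \cite{Si83}.

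\section{Preliminaries}\label{s2}

We give the proofs for $x_0\in\partial\Omega$. A function, vector field or hypersurface is \emph{symmetric} if it is invariant under reflection in $S$. Symmetric vector fields are tangent to $S$. A model meets $S$ orthogonally, since a tangency would force it to contain an open piece of $S$. Hence its unit normal is symmetric. At an interior point one drops all symmetry conditions, the doubling, and the factor $2$ in the definition of $\m_\tau$ below. The proofs are otherwise the same.

Let $\rho=e^{-|x|^2/4}$ and $r=(1+|x|^2)^{1/2}$. For a hypersurface $N\subset\R^{n+1}$ with unit normal $\nu$, put $A=D\nu$, $H_N=\tr A$ and
\begin{gather*}
F(N)=\int_N\rho,\qquad \phi_N=\tfrac12x\cdot\nu-H_N,\qquad \dv_\rho Y=\dv_NY-\tfrac12x\cdot Y,\\
L_Nu=\dv_\rho\nabla u+(|A|^2+\tfrac12)u .
\end{gather*}
The variation of $F$ in the direction $v\nu$ is $-\int_N\phi_Nv\rho$, and shrinkers are the solutions of $\phi_N=0$.

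\subsection{Fermi Coordinates}

Take $(x_0,t_0)=(0,0)$. After scaling, Fermi coordinates identify a neighborhood of $x_0$ with $B_3\cap\R^{n+1}_+$. In them the metric $g$ is close to the Euclidean metric, equals it at $0$, and satisfies $g_{j,n+1}=\delta_{j,n+1}$.

Following \cite{Ed}, Radon measures $(\bar\mu_t)$ form an \emph{integral free boundary Brakke flow} if two conditions hold. First, for almost every $t$, called a \emph{good time}, $\bar\mu_t$ is the weight of an integral varifold with tangent planes $T$, and
\begin{equation}\label{fv}
\int\dv^g_TX\,d\bar\mu_t=-\int g(H,X)\,d\bar\mu_t\qquad\text{for all $X\in C^1_c$ tangent to $S$.}
\end{equation}
Here $H\in L^2_{\rm loc}$ is tangent to $S$ on $S$. Second, for $0\le\eta\in C_c^1$ with $\partial_{n+1}\eta=0$ on $S$,
\begin{equation}\label{br}
\int\eta\,d\bar\mu_t\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big(\partial_t\eta+d\eta(H)-|H|^2\eta\big)\,d\bar\mu_t\,dt .
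\end{equation}

Throughout, $\varepsilon=e^{-\tau/2}$. The measure $\mu_\tau(B)=\varepsilon^{-n}\bar\mu_{-\varepsilon^2}(\varepsilon B)$ satisfies \eqref{fv} for the metric $g_\tau(x)=g(\varepsilon x)$, and
\[
|g_\tau-g(0)|\le C\varepsilon|x|,\qquad|\partial g_\tau|\le C\varepsilon .
\]
From now on $H$ refers to $\mu_\tau$. Uniqueness of the tangent flow means that $\mu_\tau$ converges as $\tau\to\infty$.

The full first variation of the varifold $V$ of $\mu_\tau$ is controlled as in \cite[Proposition 3.2]{Ed}. Let $\eta_s(x_{n+1})$ decrease from $1$ to $0$ on $[0,s]$. Apply \eqref{fv} to $X-\eta_sX^{n+1}\partial_{n+1}$ and let $s\to0$. Since $\partial_{n+1}^T=0$ almost everywhere on $S$, we get
\[
\delta V(X)=-\int g_\tau(H',X)\,d\mu_\tau-\int X^{n+1}d\varsigma,\qquad \varsigma=\lim_{s\to0}|\eta_s'||\partial_{n+1}^T|^2\mu_\tau\ge0,
\]
where $H'-H$ is bounded, vanishes off $S$, and is normal to $S$. The choice $X=\psi\partial_{n+1}$ bounds $\int\psi\,d\varsigma$.

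Embed the chart isometrically in a Euclidean space. The rescaled embeddings converge smoothly to a linear isometry, so Euclidean varifold theory applies with uniform constants. In particular $H\perp T$ almost everywhere \cite[5.8]{Bra}, and Allard's integral compactness theorem \cite[6.4]{All} is available. With the Sobolev inequality \cite[\S7]{All} we obtain, for $0\le\psi\in C^1_c$,
\begin{equation}\label{sob}
\int\psi\,d\|\delta V\|+\|\psi\|_{L^{n/(n-1)}(\mu_\tau)}\le C\int\big(|\nabla^T\psi|+(1+|H|)\psi\big)\,d\mu_\tau .
\end{equation}
The norm on the left is the $L^\infty$ norm if $n=1$.

\subsection{Monotonicity Formula}

Fix a radial cutoff $\zeta_0$, equal to $1$ on $B_{1/2}$ and supported in $B_1$, and let $\zeta(x)=\zeta_0(\varepsilon x)^2$. Using $g_\tau$ for the projection and the norm, define
\[
\m_\tau=2\rho\zeta\mu_\tau,\quad\Theta(\tau)=\m_\tau(\R^{n+1}_+),\quad\Phi=H+\tfrac12x^\perp,\quad D(\tau)^2=\int|\Phi|^2d\m_\tau+\varepsilon .
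\]
Let $d_V(\m,\m')$ be the supremum of $|\int\psi\,d\m-\int\psi\,d\m'|$ over smooth symmetric $\psi$ with $0\le\psi\le1$ and $|\nabla\psi|\le1$. The next lemma is a form of the monotonicity formulas in \cite{Ed,Gh}.

\begin{lemma}\label{mono}
For large $\tau$ we have $\mu_\tau(B_R)\le CR^n$ when $1\le R\le1/\varepsilon$, and $\Theta(\tau)$ has a limit $\Theta_\infty$. For a suitable $C_0$, the function $\cA(\tau)=\Theta(\tau)-\Theta_\infty+C_0e^{-\tau/2}$ satisfies, for large $\tau_1<\tau_2$,
\begin{align}
\cA(\tau_1)-\cA(\tau_2)&\ge\frac12\int_{\tau_1}^{\tau_2}D^2,\label{drop}\\
d_V(\m_{\tau_1},\m_{\tau_2})&\le\cA(\tau_1)+C\int_{\tau_1}^{\tau_2}D.\label{dist}
\end{align}
\end{lemma}

\begin{proof}
The test function $(4-|x|^2-C(t-t_1))_+^4$, with $C$ large and $t_1$ near $0$, shows that $\bar\mu_t(B_1)$ stays bounded. Thus $\mu_\tau(B_{1/\varepsilon})\le C\varepsilon^{-n}$.

In rescaled variables the integrand of \eqref{br} is $\partial_\tau\eta+\frac n2\eta+d\eta(H+\frac x2)-|H|^2\eta$. Take $\eta=2\psi\rho\zeta$, with $\psi$ as in the definition of $d_V$. Subtract $\dv_T^{g_\tau}(\eta x/2)+g_\tau(H,\eta x/2)$, which has integral zero. The result is
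\[
-\eta|\Phi|^2+2\rho\zeta\,d\psi(\Phi)+O\big(\varepsilon r^3\psi\rho\,(1+\zeta^{1/2}|\Phi|)\big).
\]
By Young's inequality,
\begin{equation}\label{loc}
\int\psi\,d\m_\tau\Big|_{\tau_1}^{\tau_2}\le\int_{\tau_1}^{\tau_2}\Big(\int\big(C|\nabla\psi||\Phi|-\tfrac12\psi|\Phi|^2\big)d\m_\tau+C\varepsilon\int_{B_{1/\varepsilon}}r^6\rho\,d\mu_\tau\Big)d\tau .
\end{equation}
Splitting at $|x|=\tau$ bounds the last spatial integral by $C(1+\tau^6\Theta)$. The case $\psi=1$ and Gronwall's lemma then bound $\Theta$. The same argument works, with uniform constants and for $t<0$, if we rescale about $(0,t')$ with $t'\ge0$ small. It gives $\bar\mu_t(B_s)\le Cs^n$ for $s^2=t'-t$, which is the area bound.

The last term of \eqref{loc} is therefore $O(\varepsilon)$. Taking $\psi=1$ gives the limit $\Theta_\infty$ and \eqref{drop}. Applying \eqref{loc} to both $\psi$ and $1-\psi$ gives \eqref{dist}.
\end{proof}

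In particular, every moment $\int r^K d\m_\tau$ is bounded, and convergence of $\mu_{\tau_i}$ is equivalent to convergence of $\m_{\tau_i}$ in $d_V$.

\subsection{Limits of Embedded Surfaces}

We adapt Ilmanen's regularity argument \cite{Ilm} to the doubled surface.

\begin{prop}\label{sheets}
In the setting of Theorem~\ref{A}, let $\tau_i\to\infty$ and $D(\tau_i)\to0$. Let $M_i$ be the union of the rescaled surface at time $\tau_i$ and its reflection. Along a subsequence, $M_i$ converges as a varifold to $m\Sigma$, where $m\ge1$ is an integer and $\Sigma$ is empty, equal to $S$, or a model of type {\rm(c)}.

In the last case there is a symmetric locally finite set $\cS$ with the following property. Let $\Sigma'\Subset\Sigma\setminus\cS$ be a symmetric domain. For large $i$, the part of $M_i$ in a thin normal tube over $\Sigma'$ is a disjoint union of symmetric, relatively open sheets $M_i^1,\dots,M_i^m$, each converging to $\Sigma'$ with multiplicity one. Every fiber of the tube, traversed in the direction $\nu$, meets all sheets, and its first meetings with them occur in the order $1,\dots,m$.
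\end{prop}

\begin{proof}
\emph{Curvature bound.} The rescaled surface is tangent to $\partial_{n+1}$ along its boundary, so $M_i$ is an embedded $C^2$ surface. It is an open subset of the abstract double $\widehat M$ of $M_t$, so its genus is bounded. Let $A$ and $H^e$ be its Euclidean second fundamental form and mean curvature vector. On $B_R$ we have $|H^e-H|\le C_R\varepsilon(1+|A|)$. For $1\le s<s'\le R$ and large $i$, the local Gauss--Bonnet estimate \cite[Theorem 3]{Ilm}, with the area and genus bounds, gives
\[
\int_{M_i\cap B_s}|A|^2\le2\int_{M_i\cap B_{s'}}|H^e|^2+\frac{C_R}{(s'-s)^2}\le\frac12\int_{M_i\cap B_{s'}}|A|^2+\frac{C'_R}{(s'-s)^2}.
\]
Iterating in the radius shows that $\int|A|^2$ is locally bounded. Hence $H^e+x^\perp/2\to0$ in $L^2_{\rm loc}$.

It follows that $M_i$, and any union of components of $M_i$ in an open set, subconverges to an $F$-stationary integral varifold. By the monotonicity formula in \cite[\S1]{Si93}, a ball centered on such a piece contains a definite amount of its area. So the convergence also holds in the local Hausdorff sense. Let $\Sigma$ be the support of the limit of $M_i$, and assume it is nonempty. The limit has bounded area ratios by Huisken's monotonicity formula.

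\emph{Regularity.} Simon's decomposition lemma \cite[Lemma 2.1]{Si93} (see also \cite{Ilm}) gives the following. For $\Lambda,\eta>0$ there is $\epsilon_0>0$ such that, if a properly embedded surface in $B_s$ passes through the center and has area at most $\Lambda s^2$ and $\int|A|^2\le\epsilon_0$, then for some $s'\in[s/4,s/2]$ each of its components in $B_{s'}$ has area at most $(1+\eta)\pi s'^2$. Choose $\eta$ small enough for Allard's regularity theorem. Let $\cS$ be the set of atoms of mass at least $\epsilon_0$ of a weak limit of $|A|^2\Hn^2\llcorner M_i$.

Let $y\in\Sigma\setminus\cS$, and apply the lemma in small balls whose centers tend to $y$. Boundedly many components come near $y$. By Allard's theorem, the limit of each is, near $y$, either zero or a smooth disc through $y$ of multiplicity one. Each component divides its ball into two parts. It also converges as a flat chain mod $2$ \cite{Wh}, so it eventually separates any two given points near $y$ on opposite sides of its limit disc. Every other component lies in one of the two parts. Thus the limit discs do not cross, and by the strong maximum principle they coincide. Hence $\Sigma\setminus\cS$ is smooth and embedded.

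Near $y\in\Sigma\cap\cS$ we have $\int_\Sigma|A|^2<\infty$ by lower semicontinuity \cite{Hut}. So $|A|=o(|x-y|^{-1})$ by the Choi--Schoen estimate \cite{ChS}. In a small punctured ball, $\Sigma$ is then a finite union of disjoint embedded annuli, each of density one at $y$. Each extends smoothly by Allard's theorem, and the maximum principle leaves only one. So $\Sigma$ is smooth. It is connected because any two shrinkers intersect \cite{CCMS}. The multiplicity is therefore a constant $m$.

\emph{Sheets.} Assume $\Sigma\ne S$. Over a small convex disc around $y\in\Sigma\setminus\cS$, the components above give $m$ local sheets. Each separates the bottom of the tube from the top, so it projects with odd degree. Of any two components, one lies on the top side of the other, and every fiber meets the other one first. This orders the local sheets.

Over the overlap of two discs, intersect a sheet of the first with a sheet of the second. By the constancy theorem, the limit of the intersection has multiplicity $0$ or $1$. If it is $0$, the intersection is eventually empty over compact subsets. So the two decompositions agree over compact subsets, and the ordering makes their labels agree. After shrinking the discs slightly, the local sheets patch together over $\Sigma'$. The same uniqueness shows that the sheets are symmetric.

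Finally, $M_i^1\to\Sigma'$ is proper and has odd degree. Pullback therefore preserves the cup product pairing on $H^1_c(\,\cdot\,;\mathbb Z_2)$, which gives $2\operatorname{genus}(\Sigma')\le\dim H^1(\widehat M;\mathbb Z_2)$. So $\Sigma$ has finite genus.
\end{proof}

\subsection{The Jacobi Operator}

Fix a model $\Sigma$ and write $L=L_\Sigma$. A model of type (c) has finitely many ends \cite{SW}. By Wang's theorem \cite{Wa}, each end is either smoothly asymptotic to a regular cone, or is a graph over a half of a shrinking cylinder, with height tending to zero in every $C^j$. On a cylindrical end, in coordinates $(z,\theta)$, the coefficients of $L$ differ from those of
\[
L_0=\partial_z^2-\tfrac z2\partial_z+\tfrac12\partial_\theta^2+1
\]
by $o(1)$ in every $C^j$. For the drift term this follows from $x^T=x-2H_\Sigma\nu$.

Distinct ends have disjoint sets of asymptotic directions. For two conical ends, apply the strong maximum principle to the flows they generate, which are smooth up to $t=0$ away from the origin. If the axis of a cylindrical end lay on the cone of another end, translates of the two ends would converge to a cylinder and a plane through its axis, and these cross. Two cylindrical ends in the same direction would differ radially by a function $v>0$ with $v\to0$, solving an equation whose coefficients differ from those of $L_0$ by $o(1)$. On $\{z\ge R\}$ with $R$ large, $z-cz^4$ is a strict subsolution for every $c>0$. So $(z-cz^4)/v$ has no positive interior maximum. Letting $c\to0$ shows that $z/v$ is bounded, which is absurd.

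Thus every model has a tubular neighborhood of uniform width, and $A$ is bounded with all derivatives. On conical ends $|\nabla^jA|\le C_jr^{-1-j}$.

All function spaces in the rest of this section consist of symmetric functions, and $L^2$, $H^1$ carry the weight $\rho$. The inequality $\|ru\|_{L^2}\le C\|u\|_{H^1}$ \cite{Eck} shows that $-L$ has discrete spectrum. Approximate its eigenfunctions with eigenvalue at most $1$ by functions in $C_c^\infty(\Sigma)$, and multiply them by a large constant. This gives $\chi=(\chi_1,\dots,\chi_\ell)$ such that
\begin{equation}\label{coer}
\widehat L:=P^*P-L\ge\tfrac12,\qquad\text{where }\ Pu=\int_\Sigma\chi u\rho,\quad P^*\lambda=\lambda\cdot\chi .
\end{equation}
The inequality persists if functions are added to the list $\chi$.

Let $C^j_\kappa$ be the space of $u$ such that $r^{-\kappa}u$ has finite $C^{j,1/2}(\Sigma)$ norm. For types (a) and (c), let $\sigma$ be a smooth positive symmetric function, equal to $r$ on conical ends and to $1$ on cylindrical ends. Using H\"older norms for the metric $\sigma^{-2}g_\Sigma$, define Banach spaces by
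\[
\|f\|_{\cY}=\|\sigma f\|_{C^{4,1/2}},\qquad\|u\|_{\cX}=\|u/\sigma\|_{C^{6,1/2}}+\|Lu\|_{\cY}.
\]
The treatment of conical ends below follows \cite{CS}.

\begin{lemma}\label{lin}
There is $\kappa_0$ such that $\widehat L^{-1}:C^4_\kappa\to C^6_\kappa$ is bounded for each $\kappa\ge\kappa_0$. For types {\rm(a)} and {\rm(c)} we also have:
\begin{enumerate}[label=\rm(\roman*)]
\item if $u\in H^1$, $Lu\in\cY$ and $u$ is bounded on the cylindrical ends, then $u\in\cX$;
\item $L\cX$ has a finite-dimensional complement in $\cY$ consisting of $C_c^\infty$ functions.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Psi_s$ be the flow of $x^T/2$ on $\Sigma$. The tensor $\nabla x^T=I-2H_\Sigma A$ is bounded with all derivatives, so the metrics $g_s=\Psi_s^*g_\Sigma$, $-1\le s\le0$, are uniformly controlled. The function $v=u\circ\Psi_s$ solves
\[
\partial_sv=\Delta_{g_s}v+(|A|^2+\tfrac12)v-(Lu)\circ\Psi_s .
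\]
The interior Schauder estimate for spatial derivatives needs H\"older continuity of the data only in space \cite{Bran}. So, for every $j\ge2$,
\begin{equation}\label{sch}
\|u\|_{C^j_\kappa}\le C\big(\|Lu\|_{C^{j-2}_\kappa}+\sup r^{-\kappa}|u|\big),
\end{equation}
and the same holds on each end separately. On a conical end we apply the Schauder estimate instead to $\sqrt{-t}\,u(x/\sqrt{-t})$ on the flow $\sqrt{-t}\,\Sigma$, $-1\le t<0$, in a fixed annulus. There the flow is smooth up to $t=0$. This bounds the $\cX$ norm on that end by $\|Lu\|_{\cY}+\sup|u|/r$.

To obtain the supremum bounds, note that \eqref{coer} gives the weak maximum principle for $L$, for $H^1$ functions, on each end outside $\operatorname{spt}\chi$. For large $\kappa$ we have $Lr^\kappa\le-r^\kappa$ outside a ball. On conical ends $Lr=O(1/r)$ and $L(1/r)=(1+o(1))/r$, so $L(r-C/r)\le-1/r$ far out. Comparison with these barriers, and interior estimates on a compact set, prove the first assertion and (i), with bounds.

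For (ii), we first solve $L_0u=f$ on $\{z\ge2\}$, for bounded $f$, with $\sup|u|\le C\sup|f|$. On the angular modes of order at least two take $u=-\int_0^\infty e^{sL_0}f\,ds$. There the semigroup on the full cylinder has supremum norm $O(e^{-s})$. On the modes of order $0$ and $1$ take $h=z^2-2$ and $h=z$ respectively, and
\[
u(z)=h(z)\int_z^\infty h(s)^{-2}e^{s^2/4}\int_s^\infty h(s')f(s')e^{-s'^2/4}\,ds'\,ds .
\]
By \eqref{sch} and a Neumann series, $L$ has a bounded right inverse far out on each cylindrical end. On conical ends we use $-\widehat L^{-1}f$. After cutting off, we have $u_1\in\cX$, depending boundedly and linearly on $f\in\cY$, such that $f_1=f-Lu_1$ is supported in a fixed compact set.

Let $u_2$ be $-\widehat L^{-1}f_1$ times a compactly supported cutoff equal to $1$ near that set. Then $f\mapsto L(u_1+u_2)-f$ is a compact operator on $\cY$ with values in $C_c^\infty$. This proves (ii).
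\end{proof}

For types (a) and (c) we enlarge $\chi$ so that $L\cX+P^*\R^\ell=\cY$. In all cases we fix a symmetric $G\in C_c^\infty(\R^{n+1};\R^\ell)$ with $G=0$ and $\partial_\nu G=\chi$ on $\Sigma$.

\subsection{The Comparison Hypersurfaces}

A \emph{formal deformation} of $\Sigma$ is a real series $y+\sum_{j\ge1}s^jX_j(y)$, $y\in\Sigma$, that solves the shrinker equation to all orders in $s$, where each $X_j$ is smooth and all its derivatives grow at most polynomially. Reparametrizations are identified.

\begin{thm}[OpenAI \cite{OAI}]\label{arcs}
Let $\Sigma\subset\R^3$ be a smooth properly embedded shrinker with finitely many ends, each conical or cylindrical. Then no formal deformation opens a cylindrical end. That is, on each such end the deformation is a formal curve of rotations applied to a formal normal graph whose coefficients are bounded with all derivatives.
\end{thm}

In \cite{OAI} this is phrased in coordinates $(b,x)$ for a formal Gaussian action; see Section 1.2 there for the statement and Sections 3--6 for the proof. The variable $b$ parametrizes an analytic family of surfaces with the same end types as $\Sigma$, and $x$ consists of one opening coordinate for each cylindrical end. A formal deformation is a formal critical arc of the action. The assertion is that $x$ vanishes along every such arc, so the deformation stays in the family that preserves the ends.

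\begin{prop}\label{fam}
Let $\Sigma$ be a model. There are $p\in(1,2)$, $K>0$ and symmetric $C^6$ hypersurfaces $N_q$, for $q\in\R^\ell$ near $0$, with the following properties as $q\to0$. Put
\[
\lambda=\lambda(q)=\int_{N_q}G\rho-q .
\]
\begin{enumerate}[label=\rm(\roman*)]
\item $N_q$ is the image of an embedding of $\Sigma$ that moves points by $o(1)r$ and tends to the inclusion in $C^6_{\rm loc}$. It has a tubular neighborhood of uniform width, and $|A|+|\nabla A|+|x\cdot\nu|\le C$.
\item $|\phi_{N_q}|+|\nabla\phi_{N_q}|\le C|\lambda|r^K$ and $|\phi_{N_q}-\lambda\cdot\partial_\nu G|\le o(1)|\lambda|r^K$.
\item $|F(N_q)-F(\Sigma)|\le C|\lambda|^p$. For type {\rm(b)}, $p=3/2$.
\end{enumerate}
\end{prop}

Three ideas in the proof are taken from \cite{OAI}: compactly supported constraints, finite Taylor expansion in the opening directions, and the use of the real Nullstellensatz. The cubic obstruction on the cylinder goes back to \cite{CM,Zhu}.

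\begin{proof}
We look for approximate critical points of $F(N)+\frac12|\int_NG\rho-q|^2$. The Euler--Lagrange equation is
\begin{equation}\label{EL}
\phi_N=\partial_\nu\log(1+\lambda\cdot G),\qquad\lambda=\int_NG\rho-q .
\end{equation}

\emph{Step 1: exact solutions.} A \emph{tilt} of an axis is a skew matrix that maps the axis and its orthogonal complement into each other. We define a finite-dimensional space $\mathfrak r$ of matrix-valued functions $\beta$ on $\Sigma$, equivariant under the reflection. For type (a), $\mathfrak r=0$. For type (b), it consists of the constant tilts of the axis $\R^k$. For type (c), $\beta$ is a sum over the cylindrical ends of a tilt of the axis of that end times a fixed cutoff, supported in the end and equal to $1$ far out. The function $J_\beta=\beta y\cdot\nu$ is unbounded wherever the tilt is nonzero, and $LJ_\beta$ has compact support.

Let $N(\beta,u)$ be parametrized by $e^{\beta(y)}(y+u(y)\nu(y))$. Put $W=(e^\beta\nu\cdot\nu_N)^{-1}$ and
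\[
\mathcal E(\beta,u,\lambda)=W\big(\phi_N-\partial_{\nu_N}\log(1+\lambda\cdot G)\big).
\]
Outside a compact set, the identity $Ay^T=2\nabla H_\Sigma$ gives
\begin{equation}\label{graph}
\mathcal E=\tfrac12(u-y\cdot\nabla u)+H_\Sigma-WH_N+u\nabla H_\Sigma\cdot(I+uA)^{-1}\nabla u=Lu+Q(u).
\end{equation}
The remainder $Q$ vanishes to second order at $u=0$. It is linear in $(A,\nabla^2u,u\nabla A)$, with coefficients analytic in $(uA,\nabla u)$. In particular it does not involve the unbounded drift.

For types (a) and (c), it follows that $\mathcal E:\mathfrak r\times\cX\times\R^\ell\to\cY$ is analytic near $0$. Its differential $L(J_\beta+u)-P^*\lambda$ is onto. On the kernel, the differential $P(J_\beta+u)-\lambda$ of $q=\int_NG\rho-\lambda$ is injective by \eqref{coer}. So the zeros of $\mathcal E$ near $0$ form a finite-dimensional analytic family $(\beta_b,u_b,\lambda_b)$, and $b\mapsto q_b$ is an immersion. For type (b) we take the family of rotations, $b=\beta$, $u_b=0$, $\lambda_b=0$. Again $b\mapsto q_b$ is an immersion by \eqref{coer}.

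Let $\mathcal T\subset\R^\ell$ be the image of its differential at $0$. We use analytic coordinates $q=q_b+a$ with $a\in\mathcal T^\perp$. For $\hat a\in\R^\ell$ put $v_{\hat a}=\widehat L^{-1}P^*\hat a$, so that $Lv_{\hat a}=P^*(Pv_{\hat a}-\hat a)$. For types (a) and (c), this identity shows that
\begin{equation}\label{tang}
v_{\hat a}\in J_\beta+\cX\ \text{ for some }\beta\in\mathfrak r\quad\Longrightarrow\quad\hat a\in\mathcal T .
\end{equation}
For type (a), Lemma~\ref{lin}(i) then gives $\mathcal T=\R^\ell$, and there is no variable $a$.

\emph{Step 2: Taylor expansion in $a$.} Keep $\beta=\beta_b$ fixed, and solve \eqref{EL} by a formal series $u_b+\sum_{|I|\ge1}a^Iu_I(b)$. By \eqref{graph}, the linearization at $u_b$ differs from $-\widehat L$ by an operator $C^6_\kappa\to C^4_\kappa$ that is analytic in $b$ and vanishes at $b=0$. The higher derivatives are bounded multilinear maps, under which weights add. By induction, Lemma~\ref{lin} gives $u_I(b)\in C^6_{\kappa_0|I|}$, each analytic near $b=0$. At $b=0$ the linear term is $v_a$.

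Substitution gives formal series $\boldsymbol\lambda(b,a)$ for $\lambda$ and $\mathcal F(b,a)$ for $F+\frac12|\lambda|^2$. Their coefficients are analytic in $b$, because for small complex $b$ the Gaussian factor is $O(e^{-|y|^2/8})$. The first variation formula, applied coefficientwise, gives
\begin{equation}\label{dF}
d\mathcal F=-\boldsymbol\lambda\cdot dq .
\end{equation}

Fix an integer $M$, to be chosen below, and let $\kappa=\kappa_0M$. Define
\[
N_q=N(\beta_b,u_b+w_q),\qquad w_q=\zeta_0\big(|a|^{1/(2\kappa+2)}y\big)\sum_{1\le|I|\le M}a^Iu_I(b).
\]
The function $w_q$ and its first six derivatives are bounded by $C|a|r^\kappa$, and hence by $C|a|^{1/2}/r$. Distinct ends of $\Sigma$ separate linearly, so (i) follows. The bound on $x\cdot\nu$ holds because \eqref{graph} is bounded.

After increasing $K$, the error in \eqref{EL} and its gradient are $O(|a|^{M+1}r^K)$. Where the cutoff equals $1$, this is Taylor's theorem. Elsewhere the error and its gradient are bounded, while $|a|^{M+1}r^K$ is bounded below. Likewise, with a superscript denoting truncation at order $M$ in $a$,
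\begin{equation}\label{trunc}
\lambda(q)=\boldsymbol\lambda^M+O(|a|^{M+1}),\qquad F(N_q)+\tfrac12|\lambda(q)|^2=\mathcal F^M+O(|a|^{M+1}).
\end{equation}
It remains to choose $M$ so that
\begin{equation}\label{key}
|a|^M\le C|\lambda(q)| .
\end{equation}
Indeed, (ii) then follows from \eqref{EL}. By \eqref{dF}, $|\nabla\mathcal F^M|\le C|\lambda|$. The \L ojasiewicz gradient inequality \cite{Loj} for the analytic function $\mathcal F^M$ then gives (iii) with some $p\in(1,2)$. For type (a), \eqref{key} is vacuous.

\emph{Step 3: type {\rm(c)}.} We claim that $a(s)=0$ for every real formal arc $(b(s),a(s))$ through $0$ on which $\boldsymbol\lambda$ vanishes. Suppose that $a(s)=s^j\hat a+\cdots$ with $\hat a\ne0$. The arc gives a formal deformation $N(\beta(s),u(s))$, whose coefficients have the required regularity by \eqref{sch}. Here
\[
u(s)=u_{b(s)}+s^jv_{\hat a}+O(s^{j+1}),
\]
and the coefficients of $u_{b(s)}$ lie in $\cX$.

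By Theorem~\ref{arcs}, on a cylindrical end the graph of $u(s)$ is a formal rotation of a graph with bounded coefficients. Rotations about the axis preserve such graphs, so we may take the rotation to be $e^{\alpha(s)}$ with $\alpha(s)$ a series of tilts. The leading coefficient of $\alpha$ adds an unbounded term to the coefficient of $u(s)$ of the same order. Hence $\alpha=s^j\alpha_j+\cdots$, possibly with $\alpha_j=0$, and $v_{\hat a}-J_{\alpha_j}$ is bounded on the end. These tilts are determined by $v_{\hat a}$, so they are equivariant. Lemma~\ref{lin}(i) and \eqref{tang} now give $\hat a\in\mathcal T$. This contradiction proves the claim.

The formal real Nullstellensatz \cite[Corollary 4.8]{AS} says that a real formal power series vanishing on all real formal arcs annihilated by an ideal lies in the real radical of that ideal. Applied to $|a|^2$, it gives an integer $j_0\ge1$ such that $|a|^{4j_0}$ plus a sum of squares belongs to the ideal $(\boldsymbol\lambda)\subset\R[[b,a]]$.

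Take $M=4j_0+2$. On an analytic arc along which $a$ has finite order $j$, the series $\boldsymbol\lambda$ has order at most $4j_0j$. So does $\boldsymbol\lambda^M$. By the curve selection lemma, the semianalytic set $\{|\boldsymbol\lambda^M|<|a|^{4j_0+1}\}$ does not accumulate at $0$. With \eqref{trunc}, this proves \eqref{key}.

\emph{Step 4: type {\rm(b)}.} Let $R$ be the radius and $z$ the axial variable. Expanding the Gaussian area of the graph of $u$, we find the cubic term
\[
F_3(u)=\frac1R\int_\Sigma\Big(\frac{u^3}6-u|\nabla_{\mathbb S}u|^2\Big)\rho ,
\]
where $\nabla_{\mathbb S}$ is the gradient along the sphere. The full kernel of $L$ consists of the functions $J+h_B$, where $J$ comes from a tilt and $h_B=z\cdot Bz-2\tr B$ with $B=B^t$ \cite{CM}. The function $J$ is odd on the sphere, and $\Delta_{\mathbb S}J=-J/2$. Therefore
\[
F_3(J+h_B)=\frac1{6R}\int h_B^3\rho=c\tr B^3,\qquad c>0 .
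\]
So the critical points of $F_3$ on the kernel have $B=0$.

Take $M=3$. We claim that $|a|^2\le C|\lambda|$. Otherwise $\lambda=o(|a|^2)$ and $a/|a|\to\hat a$ along a sequence $q\to0$. Then $w_q/|a|\to v_{\hat a}$ and $\lambda/|a|\to Pv_{\hat a}-\hat a=0$, so $Lv_{\hat a}=0$. By rotation invariance and Step 2, $dF(w_q)h=o(|a|^2)$ for each $h$ in the kernel. The quadratic part of $F$ does not contribute to this derivative. So $v_{\hat a}$ is critical for $F_3$ on the kernel, and $v_{\hat a}=J_\beta$ with $\beta\in\mathfrak r$. But then $\hat a=PJ_\beta\in\mathcal T$, a contradiction.

This proves \eqref{key}. Moreover,
\[
F(N_q)-F(\Sigma)=\tfrac12dF(w_q)w_q+O(|a|^3)=O(|\lambda||a|+|a|^3)=O(|\lambda|^{3/2}).\qedhere
\]
\end{proof}

\section{Non-concentration}\label{s3}

Fix a model $\Sigma$, an integer $m\ge1$, and good times $\tau_i\to\infty$ with
\begin{equation}\label{seq}
D(\tau_i)\to0,\qquad\mu_{\tau_i}\to m\,\Hn^n\llcorner\Sigma_+ .
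\end{equation}
We mostly omit the index $i$. It is taken large, and constants do not depend on it. Put
\[
\m=\frac1m\m_{\tau_i},\qquad q=\int G\,d\m,\qquad N=N_q,\qquad\lambda=\lambda(q).
\]
Since $G$ vanishes on $\Sigma$, both $q$ and $\lambda$ tend to $0$.

From now on all operations are Euclidean. Let $\cD X=\dv_TX-\frac12x\cdot X$. For a symmetric $C^1$ field with $|X|+|DX|\le Cr$, apply \eqref{fv} to $\rho\zeta X$. The errors from the metric and the cutoff are $O(\varepsilon)$ by the moment bounds. Since $\varepsilon\le D^2$,
\begin{equation}\label{FV}
\int\cD X\,d\m=-\int\Phi\cdot X\,d\m+O(D^2).
\end{equation}

Let $d$ be the signed distance to $N$. Fix $\delta>0$, small compared with the width of the tubular neighborhood, and let $U=\{|d|<\delta\}$. Let $\xi=\xi(d)$ be a cutoff equal to $1$ on $U$ and supported in $\{|d|<2\delta\}$. On the latter set write $\nu=\nabla d$ and $\omega=|\nabla^Td|$, and extend functions from $N$ by the nearest point projection $\pi$. Let $f$ be a smooth odd nondecreasing function of $d$, equal to $d$ on $U$ and constant for $d\ge2\delta$. Define
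\[
\ex=\begin{cases}d^2+\omega^2&\text{on }U,\\1&\text{elsewhere,}\end{cases}\qquad\qquad E^2=\int f^2d\m+|\lambda|^2+D^2 .
\]
Then $E\to0$ and $\m(U^c)\le CE^2$. By Proposition~\ref{fam}(ii),
\begin{equation}\label{phi}
\int_U\big(\phi_N^2+|\nabla\phi_N|^2\big)d\m\le CE^2 .
\end{equation}

Let $\mathbf n$ be the unit normal to $T$. Its component orthogonal to $\nu$ has length $\omega$, so $\nabla^2d(\mathbf n,\mathbf n)=O(\omega^2)$. Also $\Delta d=H_N-|A|^2d+O(d^2)$ and $x\cdot\nu=\pi(x)\cdot\nu+d$. Hence
\begin{equation}\label{Dnu}
\cD\nu=-\phi_N-(|A|^2+\tfrac12)d+O(d^2+\omega^2).
\end{equation}

The first lemma combines the tilt-excess estimate of \cite{All,Bra} with Ecker's inequality \cite{Eck}.

\begin{lemma}\label{cacc}
We have $\int(\ex+r^2f^2)\,d\m\le CE^2$.
\end{lemma}

\begin{proof}
Take $X=\xi d\,\nu$ in \eqref{FV}. For small $\delta$, \eqref{Dnu} gives $\cD X\ge\frac12\omega^2-Cd^2-\phi_N^2$ on $U$. Outside $U$, $\cD X$ is bounded. Since $|X|\le C|f|$, we obtain $\int\ex\,d\m\le CE^2$.

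Next take $X=f^2x$, for which $\cD X=nf^2+2f\nabla^Tf\cdot x-\frac12|x|^2f^2$. As $f$ is bounded and $|\nabla^Tf|^2\le C\ex$, Young's inequality gives
\[
\int|x|^2f^2d\m\le C\int(f^2+\ex)\,d\m+CD^2.\qedhere
\]
\end{proof}

We next compare the masses of $\m$ and $N$. Integrality enters through the following lemma, whose proof uses the idea of Allard's strong constancy lemma \cite{All86}.

\begin{lemma}\label{int}
Let $\theta\in L^1(B_3^n)$ be integer valued, with $|\int\theta\dv Z|\le\epsilon\|Z\|_{C^1}$ for all $Z\in C^1_c(B_3^n;\R^n)$. Let $\eta\in C_c^\infty(B_1^n)$ have integral $1$. Then $\int\theta\eta$ lies within $C(n,\eta)\epsilon$ of an integer.
\end{lemma}

\begin{proof}
By the Hahn--Banach and Riesz theorems, $\partial_j\theta=\sum_k\partial_k\varpi_{jk}$ for measures $\varpi_{jk}$ of mass at most $C\epsilon$. Mollify at a small scale $s$, and let $\theta_1=\sum\partial_j\partial_k\Delta^{-1}\varpi^s_{jk}$. Then $\theta_2=\theta^s-\theta_1$ is harmonic in $B_2$.

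Tested against a fixed smooth function, both $\theta_1$ and $\nabla\theta^s$ are $O(\epsilon)$. The mean value property therefore gives $|\nabla\theta_2|\le C\epsilon$ on $B_1$, and then $|\theta_2-\int\theta^s\eta|\le C\epsilon$ on $B_1$. By the Calder\'on--Zygmund weak $(1,1)$ estimate, $|\theta_1|\le C\epsilon$ on at least half of $B_1$. On that set $|\theta^s-\int\theta^s\eta|\le C\epsilon$. Now let $s\to0$, and use that $\theta^s\to\theta$ in $L^1$.
\end{proof}

\begin{prop}\label{mass}
Let $\psi$ be either $1$ or a fixed symmetric function in $C_c^\infty(\R^{n+1})$. Then
\[
\int_U\psi\circ\pi\,d\m=\int_N\psi\rho+O(E^2).
\]
In particular, $\Theta(\tau_i)=mF(N)+O(E^2)$.
\end{prop}

\begin{proof}
\emph{Tangential variations.} Use coordinates $x=y+d\,\nu(y)$, $y\in N$. In them $\rho(x)\,dx=\mathcal J\rho(y)\,d\Hn^n(y)\,dd$, where
\[
\log\mathcal J=-d\,\phi_N+\big(\log\det(I+dA)-dH_N\big)-d^2/4 .
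\]
Let $Y$ be a symmetric tangent field on $N$ with $\|Y\|_{C^1}\le1$, and let $X=(Y,0)$ in these coordinates. Then
\[
\dv X-\tfrac12x\cdot X=\dv_\rho Y-d\,Y\cdot\nabla\phi_N+O(d^2).
\]
The Lie derivative of the Euclidean metric along $X$ has no normal components, so $D_{\mathbf n}X\cdot\mathbf n=O(\omega^2)$. Thus $\cD X=\dv_\rho Y+O(\ex+|\nabla\phi_N|^2)$ on $U$. Outside $U$ we have $|\cD(\xi X)|\le Cr$. Moreover $|\Phi\cdot X|\le C|\Phi|(\omega+\varepsilon r)$, because $X\perp\nu$ and $\Phi$ is $g_\tau$-normal to $T$. Applying \eqref{FV} to $\xi X$, with \eqref{phi} and Lemma~\ref{cacc}, we get
\begin{equation}\label{tan}
\int_U\dv_\rho Y\,d\m=O(E^2).
\end{equation}

\emph{One patch.} Choose a coordinate ball in $\Sigma_+$ away from $S$, and transfer it to $N$. For $y$ in this patch, let $\theta(y)$ be the sum of the multiplicities of the varifold over $\pi^{-1}(y)\cap U$. The tangential Jacobian of $\pi$ satisfies
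\[
\rho(y)J_T\pi=\rho(x)|\mathbf n\cdot\nu|/\mathcal J=\rho(x)\big(1+O(\ex+\phi_N^2)\big).
\]
For $h$ supported in the patch, the area formula gives
\[
\int_Uh\,d\m=\frac2m\int_Nh\theta\rho+O(E^2\sup|h|).
\]
In coordinates, $(\dv_\rho Y)\rho\,d\Hn^n$ is the ordinary divergence of $\rho\sqrt{\det g_N}\,Y$. So \eqref{tan} gives the hypothesis of Lemma~\ref{int} with $\epsilon=CE^2$. By \eqref{seq}, the integer in its conclusion is $m$. We obtain a symmetric function $\psi_0$ on $N$, bounded in $C^1$ and supported in the patch and its mirror image, with
\[
\int_N\psi_0\rho=1,\qquad\int_U\psi_0\,d\m=1+O(E^2).
\]

\emph{Conclusion.} By \eqref{tan}, it suffices to solve $\dv_\rho Y=\psi-(\int_N\psi\rho)\psi_0$ with $\|Y\|_{C^1}\le C$. Averaging then makes $Y$ symmetric. If $\psi$ is $C^1$ with compact support, this is the Poincar\'e lemma with compact supports on a fixed connected domain of $\Sigma$.

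For $\psi=1$, let $Z=x^T/|x|$ on $N$ outside a large ball, and let $\Psi_s$ be its flow. By Proposition~\ref{fam}(i), $Z|x|\ge\frac12$ and $\dv_\rho Z\le-|x|/4$ there, while $\nabla Z$ and $\nabla\dv_\rho Z$ are bounded. Hence
\[
h(y)=\int_0^\infty\exp\Big(\int_0^s(\dv_\rho Z)(\Psi_{s'}y)\,ds'\Big)ds
\]
is bounded in $C^1$. Differentiating along the flow gives $\dv_\rho(-hZ)=1$. Cutting off this field inside a larger ball reduces the problem to the compactly supported case.
\end{proof}

\section{The main argument}\label{s4}

We keep the notation of Section~\ref{s3}.

\begin{prop}\label{ED}
Assume \eqref{seq}. Suppose that $m=1$, or that $n=2$ and the sequence has sheets as in Proposition~\ref{sheets}. Then $E\le CD$.
\end{prop}

\begin{proof}
Otherwise $D/E\to0$ along a subsequence. Put $w_i=f/E$. By Lemma~\ref{cacc},
\begin{equation}\label{H1}
\int\big(r^2w_i^2+|\nabla^Tw_i|^2\big)d\m\le C .
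\end{equation}
We may assume that $\lambda/E\to\hat\lambda$, and that the signed measures $w_i\m$ converge weakly to $2w\rho\,\Hn^n\llcorner\Sigma_+$ with $w\in L^2$. Extend $w$ symmetrically. We will show that $\hat\lambda=0$ and $\int w_i^2d\m\to0$, which contradicts the definition of $E$.

\emph{Step 1: the weak limit vanishes.} Let $\psi\in C_c^\infty(\R^{n+1})$ be symmetric, put $\bar\psi=\psi\circ\pi$, and take $X=\xi(\bar\psi\nu-d\,\nabla\bar\psi)$. In $\cD X$ the two terms $\nabla^T\bar\psi\cdot\nabla^Td$ cancel. By \eqref{Dnu}, on $U$,
\[
\cD X=-\bar\psi\phi_N-d\,L_N\psi+O(\ex).
\]
Hence \eqref{FV} gives
\begin{equation}\label{weak}
\int_U\big(\bar\psi\phi_N+d\,L_N\psi\big)d\m=O(E^2+D).
\end{equation}
Divide by $E$ and use Proposition~\ref{fam}(ii). In the limit, $\int_\Sigma(\psi P^*\hat\lambda+wL\psi)\rho=0$. This also holds trivially for odd $\psi$. So $w$ is smooth and $Lw=-P^*\hat\lambda$ on $\Sigma$. Testing with cutoffs of $w$ shows that $w\in H^1$.

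By Taylor's formula and Proposition~\ref{mass},
\[
-\lambda=\int G\,d\m-\int_NG\rho=\int_Ud\,\partial_\nu G\,d\m+O(E^2).
\]
Thus $\hat\lambda=-Pw$, and so $\widehat Lw=0$. By \eqref{coer}, $w=0$ and $\hat\lambda=0$.

\emph{Step 2: no concentration.} Since $|w_i|\le C/E$, we have $\int|\Phi|w_i^2d\m\le CD/E$. Apply \eqref{sob} to $w_i^2$ times a fixed cutoff. It shows that $w_i^2$ is locally bounded in $L^{n/(n-1)}$, up to $S$. The tails are uniformly small by \eqref{H1}. The limit measure vanishes on $S\cup\cS$, where $\cS=\emptyset$ if $m=1$. So it suffices to prove that $w_i\to0$ in measure on compact sets disjoint from $S\cup\cS$.

\emph{Step 3: no oscillation.} Let $m=1$, and work in a ball disjoint from $S$. Along a subsequence, the pushforwards of $\mu_{\tau_i}$ by $x\mapsto(x,w_i(x))$ converge to a measure $d\Hn^n(y)\otimes\mathsf P_y$ on $\Sigma\times\R$. Each $\mathsf P_y$ is a probability measure with mean $w(y)$.

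Restrict the varifolds to $\{w_i>c\}$. This adds to the first variation a slice term, whose mass has integral over $c$ at most $C\int|\nabla^Tw_i|\,d\mu_{\tau_i}$ \cite[4.10]{All}. By Fatou's lemma, for almost every $c$ the restrictions have bounded first variation along a subsequence. Allard's compactness theorem shows that their limit is integral. Its density is $\mathsf P_y((c,\infty))$, which must therefore be $0$ or $1$ for almost every $y$. So $\mathsf P_y$ is the Dirac mass at $w(y)=0$. This finishes the case $m=1$.

\emph{Step 4: several sheets.} The upper half of each sheet is itself a free boundary surface. So \eqref{weak} holds on each sheet separately, for test functions supported over $\Sigma'$. The argument of Step 3 also applies to each sheet. Exhausting $\Sigma\setminus\cS$, we obtain smooth symmetric functions $w^1,\dots,w^m$ on $\Sigma\setminus\cS$ with
\[
Lw^j=0,\qquad\sum_jw^j=mw=0,
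\]
such that $w_i-w^j\to0$ in measure on $M_i^j$. Here $w^j$ is extended along the normal fibers of $\Sigma$.

The function $w_i$ increases along these fibers. Evaluating it where a fiber first meets each sheet gives $w^1\le\dots\le w^m$. We now argue as in \cite{CM12}. If $w^m-w^1$ does not vanish identically, it is a positive Jacobi field on $\Sigma\setminus\cS$. Then $\int\psi L\psi\,\rho\le0$ for all $\psi\in C^\infty_c(\Sigma\setminus\cS)$. Points have zero capacity, so $-L\ge0$ on all of $\Sigma$. This is false, because each component of $\nu$ satisfies $L\nu_j=\frac12\nu_j$. Hence the $w^j$ are equal, and so they all vanish.
\end{proof}

This yields the \L ojasiewicz inequality.

\begin{prop}\label{loj}
Let $\Sigma$ be a model, and suppose that $m\Hn^n\llcorner\Sigma_+$ is a subsequential limit of $\mu_\tau$. Assume that $m=1$ or that the flow is as in Theorem~\ref{A}. Put $\m_\infty=2m\rho\Hn^n\llcorner\Sigma_+$, and let $p$ be as in Proposition~\ref{fam}. There are $\epsilon_1,C>0$ such that
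\[
\cA(\tau)\le CD(\tau)^p
\]
at every good time $\tau\ge1/\epsilon_1$ with $d_V(\m_\tau,\m_\infty)<\epsilon_1$.
\end{prop}

\begin{proof}
The area bound gives $\Theta_\infty=mF(\Sigma)$. If the assertion fails, there are good times $\tau_i\to\infty$ with $\m_{\tau_i}\to\m_\infty$ and $\cA(\tau_i)>iD(\tau_i)^p$. Then \eqref{seq} holds. Pass to a subsequence as in Proposition~\ref{sheets} if $m>1$. By Propositions~\ref{mass}, \ref{fam}(iii) and \ref{ED},
\[
\cA(\tau_i)\le m\big(F(N)-F(\Sigma)\big)+CE^2\le C|\lambda|^p+CE^2\le CD^p .
\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{A} and~\ref{B}]
We first show that $\m_\tau\to\m_\infty$ under the hypotheses of Proposition~\ref{loj}. The function $\cA$ is positive and decreases to $0$. Suppose that $\tau_1$ is large and $d_V(\m_\tau,\m_\infty)<\epsilon_1$ on $[\tau_1,\tau_2)$. By \eqref{drop}, almost everywhere on this interval,
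\begin{equation}\label{ode}
-\cA'\ge\tfrac12D^2\ge cD\cA^{1/p}\ge c'\cA^{2/p}.
\end{equation}
Since $\cA$ is monotone, integration gives $\int_{\tau_1}^{\tau_2}D\le C\cA(\tau_1)^{1-1/p}$. Also $\int_{\tau_2}^{\tau_2+1}D\le(2\cA(\tau_1))^{1/2}$ by \eqref{drop}. So \eqref{dist} gives
\begin{equation}\label{len}
d_V(\m_{\tau_1},\m_\tau)\le C\cA(\tau_1)^{1-1/p}\qquad\text{for }\tau_1\le\tau\le\tau_2+1 .
\end{equation}

Choose $\tau_1$ far along the sequence that converges to $\m_\infty$. Then \eqref{len} shows that the bound $d_V(\m_\tau,\m_\infty)<\epsilon_1$ always extends by one more unit of time. So it holds for all $\tau\ge\tau_1$, and \eqref{len} holds for all large $\tau_1\le\tau$. Hence $\m_\tau\to\m_\infty$. By \eqref{ode}, $\cA(\tau)\le C\tau^{-p/(2-p)}$, and therefore
\[
d_V(\m_\tau,\m_\infty)\le C\tau^{-\gamma},\qquad\gamma=\frac{p-1}{2-p}.
\]
For $p=3/2$ we have $\gamma=1$. To get the estimate in Theorem~\ref{B}, extend $\psi/\rho$ symmetrically, mollify and normalize. This proves Theorem~\ref{B}.

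For Theorem~\ref{A}, let $\tau_i\to\infty$ be any sequence along which $\mu_{\tau_i}$ converges. By \eqref{drop}, there are $\tau_i'\in[\tau_i,\tau_i+1]$ with $D(\tau_i')\to0$. By \eqref{dist}, $\mu_{\tau'_i}$ has the same limit. Proposition~\ref{sheets} shows that this limit is either $m\Hn^2\llcorner\Sigma_+$ for a model $\Sigma$, or a nonnegative multiple of $\Hn^2\llcorner S$.

If the first case occurs for some sequence, then $\mu_\tau$ converges by the argument above. Otherwise every limit is a multiple of $\Hn^2\llcorner S$, and the multiple is determined by $\Theta_\infty$. In both cases the tangent flow is unique.
\end{proof}

\end{document}
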